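# Categoricity in abstract elementary classes: where the tail begins

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that an abstract elementary class categorical in arbitrarily large cardinals is categorical in *every* cardinal from the first beth fixed point above its Löwenheim–Skolem number on.

## §0 Introduction

Our main result is Theorem 0.1. It names a cardinal from which an eventually categorical abstract elementary class (a.e.c.) is categorical without interruption. No amalgamation, tameness, large cardinal or cardinal arithmetic is assumed.

**0.1 Theorem.** *Let $\mathfrak K$ be an a.e.c. and let $\kappa$ be the first cardinal above $\mathrm{LS}(\mathfrak K)$ with $\beth_\kappa=\kappa$.*

1) *If $\mathfrak K$ is categorical in arbitrarily large cardinals, then it is categorical, and has amalgamation, in every $\theta\ge\kappa$.*

2) *Let $W$ be a transitive model of ZFC which includes $V_{\kappa+1}$. The assumption of (1) holds in $W$ iff it holds in $V$.*

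So a categoricity spectrum is either bounded or includes $[\kappa,\infty)$. By (2), forcing which adds no subset of $\kappa$ cannot change which case occurs. Also by (2), if $\theta>\kappa$ and $V_\theta\models\mathrm{ZFC}$, then categoricity in unboundedly many cardinals below $\theta$ goes up to all cardinals.

Write $h(\theta)=\beth_{(2^\theta)^+}$ and $\lambda=\mathrm{LS}(\mathfrak K)$, so $\kappa=\sup_n h^n(\lambda)$. Shelah's categoricity conjecture was the test problem behind the good frames of [Sh 600], and it is usually stated with the threshold $h(\lambda)$. Explicit thresholds are known under additional assumptions: amalgamation and a successor starting cardinal in [Sh 394], amalgamation and the weak GCH in [SV24] and [Va19], a strongly compact cardinal in [SV24]. For general classes, good frames at certain beth fixed points were found in [Sh 734]; see also [BV15]. The qualitative conjecture was proved in a recent preprint.

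**0.2 Fact** ([OA26a, §1.1]). *An a.e.c. categorical in arbitrarily large cardinals is categorical in all sufficiently large cardinals.*

That work prescribes no bound for the beginning of the tail, and it lists such a bound as a further question. Its companion [OA26b] shows that under CH the tail need not have begun at $h(\lambda)$. So $h(\lambda)$ cannot replace $\kappa$ in 0.1.

We use 0.2 as a black box, both for $\mathfrak K$ and for auxiliary classes. The second use comes from the following idea.

**0.3 Thesis.** One should go up in cardinality for all classes at once, because uniqueness of amalgams in one a.e.c. is categoricity of another.

This replaces the induction on $n$-dimensional systems of [Sh 87b], [SV24] and [OA26a], of which it is a descendant.

In §1 and §2 we develop types, non-forking, prime models and minimal types in one large cardinal $\mu$ of cofinality $\aleph_0$. The methods of these two sections are not new. Working with short tuples in such a cardinal comes from [Sh 734]. Dominated extensions and minimal types are used in that setting in [OA26a], and the geometric picture goes back to [BL71]. We give proofs because we need all bounds to be finite iterates of $h$.

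In §3 we go down from $\mu$ to $\kappa$. In §4 we attach to $\mathfrak K$ a class of spans, show that it is categorical in $\mu$, and prove the inductive step. In §5 we deduce 0.1.

Two questions remain. We do not know whether $\kappa$ is optimal; the class of [OA26b] is categorical from $h(\aleph_1)$ on. We also do not bound how large a *single* categoricity cardinal must be to give the assumption of 0.1(1).

**Reading instructions.** For the inductive step alone, read 4.1–4.4 and §5. For the downward step, read the statements in §1 and §2, and then §3. Basic facts on a.e.c.'s are in [Sh 600, §1].

## §1 Types of small tuples

We define types of tuples of length less than $\mu$ and obtain a homogeneous model in which to work.

**1.1 Conventions.**

1) $\mathfrak K$ is an a.e.c. with arbitrarily large models, and $\lambda=\mathrm{LS}(\mathfrak K)\ge|\tau_{\mathfrak K}|+\aleph_0$. "Submodel", "embedding" and $\le$ refer to $\le_{\mathfrak K}$. A *$\theta$-tuple* has at most $\theta$ entries.

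2) A cardinal $\mu>\lambda$ is *suitable* if $\beth_\mu=\mu$ and $\mathrm{cf}(\mu)=\aleph_0$. Then $\theta<\mu$ implies $h(\theta)<\mu$.

3) Fix an Ehrenfeucht–Mostowski template with $\lambda$ terms. So $\mathrm{EM}(I)\in K$ for each linear order $I$, and $I\subseteq J$ implies $\mathrm{EM}(I)\le\mathrm{EM}(J)$. A tuple from $\mathrm{EM}(I)$ has the form $t(\bar s)$, where $t$ is a sequence of terms and $\bar s$ is a sequence from $I$. Its *support* is the range of $\bar s$. Its *pattern* is $t$ together with the order relations among the entries of $\bar s$.

**1.2 Fact** (Morley's method; [Mo65], [Sh:c, VII §5]). *Let $\mathfrak A$ have Skolem functions and a vocabulary of size $\le\theta$. Let $P$ be a definable set of size $\ge h(\theta)$, and let $L$ be an infinite linear order. There is $\mathfrak A^*$, generated by an indiscernible sequence $\langle a_l:l\in L\rangle$ of distinct members of $P^*$, with the following property. For each $n<\omega$ and each cardinal $\varrho<h(\theta)$, there is a sequence of length $\varrho$ in $P$ all of whose increasing $n$-tuples have the type of the increasing $n$-tuples of the $a_l$.*

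By *stretching $P$ over $Z$* we mean the following use of 1.2, with $L=\mu$ unless we say otherwise. The structure $\mathfrak A$ contains:

- the members of $K$, embeddings and EM presentations under discussion;
- the functions of the presentation theorem [Sh 88] witnessing membership in $K$ and the embeddings;
- predicates and functions giving each element of an EM model a fixed representation;
- constants for the elements of $Z$.

Every finite tuple of $\mathfrak A^*$ has a type realized in $\mathfrak A$. Hence the starred objects are again members of $K$, embeddings and EM presentations. The pattern of a tuple is determined by the first order types of pairs of its entries, so $Z$ keeps its pattern. If $|L|\ge\theta$, then $P^*$ and $\mathfrak A^*$ have size $|L|$.

**1.3 Hypothesis** (for §§1–3). $\mu$ is suitable, and $\mathfrak K$ is categorical in $\mu$, $\mu^+$ and $\nu=2^\mu$. *Small* means of size $<\mu$, and $\theta$ ranges over $[\lambda,\mu)$.

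**1.4 Claim** (cf. [Ku08], [Sh 734]). *Embeddings between members of $K_\nu$ are $\mathbb L_{\infty,\mu^+}$-elementary.*

*Proof.* We use induction on formulas. The only case needing an argument is $\varphi(\bar x)=\exists\bar y\,\psi$, which is preserved upward by the induction hypothesis. As $\nu^\mu=\nu$, we can build a chain in $K_\nu$ of length $\nu\cdot\mu^+$ which attends to every $\mu$-tuple of its union, and makes $\varphi$ true of it if some extension does. The union reflects $\varphi$ from all its extensions in $K_\nu$. By categoricity, so does every member of $K_\nu$. $\square_{1.4}$

For $|I|\le\nu$ and small $\bar a$ in $\mathrm{EM}(I)$, let $\mathrm{tp}_I(\bar a)$ be its $\mathbb L_{\infty,\mu^+}$-type in $\mathrm{EM}(J)$, where $J\supseteq I$ has size $\nu$. By 1.4 and amalgamation of linear orders, this depends only on the pattern of $\bar a$.

**1.5 Claim.** *Let $\|M\|\ge h(\theta)$, let $\bar a$ be a $\theta$-tuple from $M$, and let $f_\ell:M\to\mathrm{EM}(I_\ell)$ be embeddings, where $|I_\ell|\le\nu$ for $\ell=1,2$. Then $\mathrm{tp}_{I_1}(f_1\bar a)=\mathrm{tp}_{I_2}(f_2\bar a)$.*

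*Proof.* Stretch $M$ over $\bar a$ with $L=\nu$. The patterns of the $f_\ell\bar a$ do not change, and 1.4 applies to both $f_\ell^*$. $\square_{1.5}$

**1.6 Definition.** Let $\|M\|\ge h(h(\theta))$ and let $\bar a$ be a $\theta$-tuple from $M$. Choose $M_1\le M$ of size $h(\theta)$ containing $\bar a$. Stretching $M$ over $M_1$ gives an embedding $f:M_1\to\mathrm{EM}(\mu)$. Put $\mathrm{tp}(\bar a;M)=\mathrm{tp}_\mu(f\bar a)$.

Any two choices of $M_1$ lie in a third. So by 1.5 this type is well defined and is preserved by embeddings. We usually omit $M$, and write $\bar a\equiv_C\bar b$ for $\mathrm{tp}(\bar aC)=\mathrm{tp}(\bar bC)$.

For $N\le N'$ in $K_\mu$ and small $\bar b$ in $N'$, the *type of $\bar b$ over $N$* is the function $\bar c\mapsto\mathrm{tp}(\bar b\bar c)$ on small tuples from $N$.

**1.7 Claim.** *Let $N,N'\in K_\mu$, and put $\theta^*=h(2^\theta)$.*

1) *If $\bar a,\bar b$ from $N$ and $\bar a'$ from $N'$ are small and $\bar a\equiv\bar a'$, then $\bar a\bar b\equiv\bar a'\bar b'$ for some $\bar b'$ from $N'$. Hence $(N,\bar a)\cong(N',\bar a')$.*

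2) *Over a subset of $N$ of size $\le2^\theta$ there are at most $2^\theta$ types of tuples of length $\theta$.*

3) *If $\bar d_\alpha$, for $\alpha<h(\theta)$, are tuples of length $\theta$ from $N$, then $\bar d_\alpha\bar d_\beta\equiv\bar d_\beta\bar d_\alpha$ for some $\alpha<\beta$.*

4) *Two types of $\theta$-tuples over $N$ which agree on all $\theta^*$-tuples are equal.*

*Proof.* 1) Let $N'=\mathrm{EM}(\mu)$, and let $\theta$ bound the lengths. Choose an interval $G\subseteq\mu$ of order type $\theta^+$ disjoint from the support of $\bar a'$. Let $J$ be $\mu$ with $G$ replaced by $G+\nu$. There is a tuple as required in $\mathrm{EM}(J)$. The part of its support in $G+\nu$ can be moved into $G$ preserving order, which gives $\bar b'$. The isomorphism follows by back and forth in $\omega$ steps.

2) A subset of $\mu$ of size $\le 2^\theta$ has at most $2^\theta$ cuts, so there are at most $2^\theta$ patterns over it.

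3) Suppose not. Take a linear order $L$ of size $\mu$ with subsets $L_0,L_1$ such that $|L_0|\le2^\theta<|L_1|$ and any two points of $L_1$ have a point of $L_0$ between them. Stretch the index set along $L$. The resulting $\bar d_l$, for $l\in L_1$, have distinct types over $\bigcup_{k\in L_0}\bar d_k$. This contradicts (2).

4) Write $N=\mathrm{EM}(I)$, where $I$ is dense and every nonempty open interval has size $\mu$. Let $J\subseteq I$ be small and have at least $\theta^*$ points between any two of its points. Every small subset of $I$ lies in such a $J$, so it suffices to compare the two types over $\mathrm{EM}(J)$. By (1), realize their restrictions to $\mathrm{EM}(J)$ by $\bar b_1,\bar b_2$ in $N$, with joint support $S$.

Divide $J\setminus S$ into at most $2^\theta$ classes according to the cut realized over $S$. Each class is a singleton or has size $\ge\theta^*$. Let $J_0$ consist of $J\cap S$, the singletons, and $\theta^*$ points from each other class. By assumption and (1), an automorphism $g$ of $N$ fixes $\mathrm{EM}(J_0)$ and maps $\bar b_1$ to $\bar b_2$.

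Take a set $P$ of size $\theta^*$ and an injection $e_C:P\to J_0\cap C$ for each large class $C$. Stretch $P$ over $S$ and the singletons, along an order of size $\mu$ containing $J$ and its reverse. Each $e_C^*$ is strictly monotone on the indiscernibles. So there is an order embedding $\pi:S\cup J\to I^*$ over $S$ with $\pi(J)\subseteq J_0^*$.

Now $g^*$ shows that $\bar b_1,\bar b_2$ have the same type over $\mathrm{EM}(\pi J)$. Types depend only on patterns, so the same holds over $\mathrm{EM}(J)$. $\square_{1.7}$

Call $H$ *$\theta$-closed* if it is an elementary submodel of a large enough $(\mathcal H(\Omega),\in)$, has size $2^\theta$, is closed under $\theta$-sequences, and contains the objects fixed so far.

**1.8 Claim.** *Let $N=\mathrm{EM}(\mu)$ and let $H$ be $\theta$-closed. For every $\theta$-tuple $\bar d$ from $N$ there is a type $p\in H$ over $N$ whose restriction to $H\cap N$ is realized by $\bar d$. For finite $\bar d$, the type $p$ belongs to a set of at most $\mu$ types which does not depend on $H$.*

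*Proof.* Write $\bar d=t(\bar s)$. For each entry $s\notin H$ let $\gamma_s=\min(H\cap(s,\mu])$. Add to $\mu$ a new point $s^*$, below $\gamma_s$ and above all smaller ordinals. Order the new points among themselves as the $s$ are ordered. Put $s^*=s$ for $s\in H$.

Then $\bar s^*$ and $\bar s$ have the same order type over $H\cap\mu$, and $H\cap N=\mathrm{EM}(H\cap\mu)$. Let $p$ be the type of $t(\bar s^*)$ over $N$. It is defined from a $\theta$-sequence of members of $H$, so $p\in H$. For finite $\bar d$ it is defined from finitely many terms and ordinals $\le\mu$. $\square_{1.8}$

**1.9 Claim.** *Let $N\in K_\mu$.*

1) *There are at most $\mu$ types of finite tuples over $N$.*

2) *If types $r(\bar x,\bar y)$ and $s(\bar x,\bar z)$ over $N$ agree on $\bar x$, then some type $u(\bar x,\bar y,\bar z)$ over $N$ extends both.*

3) *Let $N\le N_1,N_2$ in $K_\mu$, and let $\bar b_\ell\in N_\ell$ be small tuples, possibly empty, with the same type over $N$. Then $N_1,N_2$ have an amalgam over $N$ identifying $\bar b_1$ with $\bar b_2$.*

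*Proof.* Let $\theta$ bound the number of variables, and let $H$ be $\theta^*$-closed. By elementarity and 1.7(4), two types in $H$ which agree on $H\cap N$ are equal.

1) Given $p\in H$, realize its restriction to $H\cap N$ in $N$ and apply 1.8.

2) By 1.7(1), some tuple in $N$ realizes both $r$ and $s$ over $H\cap N$. Apply 1.8 to it.

3) Write $N=\bigcup_n C_n$ and $N_\ell=\bigcup_n B_{\ell,n}$ as increasing unions of small sets, where $B_{\ell,0}=\bar b_\ell$ and the later $B_{\ell,n}$ are submodels. Using (2) twice at each step, choose increasing types $u_n(\bar x_n,\bar y_n)$ over $N$ whose two halves are the types of $B_{1,n}$ and $B_{2,n}$, with $u_0$ saying $\bar x_0=\bar y_0$.

By 1.7(1), realize the types $u_n(C_n)$ by increasing tuples in one member of $K_\mu$. The unions are embeddings of $N_1$ and $N_2$. They agree on $N$ and identify the $\bar b_\ell$, since types record equalities. $\square_{1.9}$

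So $\mathfrak K_\mu$ has amalgamation and is stable. By [Sh 600, 1.14, 1.17], the member $\mathfrak C$ of $K_{\mu^+}$ is saturated and model homogeneous.

**1.10 Convention.** A *model* now means a submodel of $\mathfrak C$ of size $\mu$. Isomorphisms between models extend to automorphisms of $\mathfrak C$. Two small tuples have the same type over a small set, or over a model, iff they are conjugate over it in $\mathfrak C$.

## §2 Non-forking, hulls and minimal types

The aim is 2.9: a model is determined, over a smaller model, by a maximal free set.

**2.1 Definition.** A *global type* is a function on the small tuples of $\mathfrak C$ whose restriction to each model is a type over that model. Let $p$ be a global type, or a type over a model, in $\le\theta$ variables. Put $\sigma(\theta)=h(\theta^*)$.

1) $\bar b\models p|C$ means that $\mathrm{tp}(\bar b\bar c)=p(\bar c)$ for all small $\bar c$ from $C$.

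2) A *base* of $p$ is a set $E$ of at most $\sigma(\theta)$ tuples from its domain such that, for every $\theta^*$-tuple $\bar c$ from its domain, some member of $E$ realizes $p|\bar c$.

3) $p$ is *invariant over* $A$ if $p(\bar c)$ depends only on the type of $\bar c$ over $A$. It is *based on* $S$ if it is invariant over a subset of $S$ of size $\le\sigma(\theta)$.

For finitely many variables we take $\theta=\lambda$. Put $\sigma=\sigma(\lambda)$ and $\rho=h(\sigma)$.

**2.2 Claim.** *Let $p$ be as in 2.1.*

1) *Let $F$ be a set of tuples from the domain of $p$. If every restriction of $p$ to a set of size $\le\sigma(\theta)$ is realized in $F$, then $F$ includes a base of $p$.*

2) *If a base of $p$ is a union of countably many sets, then one of them is a base.*

3) *$p$ is invariant over the entries of any base.*

4) *A type over a model $N$ has exactly one global extension invariant over a small subset of $N$. This extension is based on $N$, and every base of the given type is a base of it.*

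5) *Any two models on which a global type is based are conjugate by an automorphism fixing that type.*

*Proof.* 1) Otherwise choose $\theta^*$-tuples $\bar c_\alpha$ and $\bar b_\alpha\in F$, for $\alpha<\sigma(\theta)$, such that $\bar b_\alpha\models p|\bar c_\beta$ iff $\beta\le\alpha$. As $\mathrm{cf}(\sigma(\theta))>2^{\theta^*}$, we may assume that $p(\bar c_\alpha)$ is constant. By 1.7(3) there are $\alpha<\beta$ with $\bar b_\alpha\bar c_\beta\equiv\bar b_\beta\bar c_\alpha$, a contradiction.

2) Otherwise concatenate countably many counterexamples.

3) We may assume that $p$ is over a model $N$. Let $g$ be an automorphism of $N$ fixing the base, and let $\bar c$ be a $\theta^*$-tuple. A member of the base realizing $p$ over $\bar c\cup g\bar c$ shows that $p(\bar c)=p(g\bar c)$. So $gp=p$ by 1.7(4). Now use 1.7(1).

4) By (1) the type has a base $E$. Put $\hat p(\bar c)=p(\bar c')$, where $\bar c'\in N$ and $\bar c'\equiv_E\bar c$. On any model containing $E$, this is the image of $p$ under an isomorphism over $E$. So $\hat p$ is a global type with base $E$. Uniqueness follows from 1.7(1).

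5) By 1.7(1), each is conjugate in this way to a model containing both. $\square_{2.2}$

We call the extension in 2.2(4) of the type of $\bar b$ over $N$ *the global type of $\bar b$ over $N$*. We write $\bar b\downarrow_NC$ if $\bar b$ realizes it over $N\cup C$.

**2.3 Claim.** *Let $M\le\mathfrak C$ be small, and consider global types in $\le\theta$ variables.*

1) *Suppose $A\subseteq M$, $|A|+\sigma(\theta)\le\vartheta$ and $h(\vartheta)\le\|M\|$. If $\bar b_i\models r_i|M$ for all $i<\vartheta$, then there is a model $N\supseteq A$ with $\bar b_i\models r_i|N$ for all $i<\vartheta$.*

2) *Suppose $\|M\|\ge h(\sigma(\theta))$, the types $r,r'$ agree on $M$, and $r$ is based on $M$. Then they agree on a model on which $r$ is based. If $r'$ is also based on $M$, then $r=r'$.*

*Proof.* 1) By 2.2(1), $r_i$ has a base $E_i$ consisting of realizations of $r_i|M$. Let $Z$ consist of $A$, the $\bar b_i$ and the $E_i$, and take a model $P\cong\mathrm{EM}(\mu)$ containing $M\cup Z$. For each $\bar e\in E_i$, choose an automorphism of $P$ over $M$ mapping $\bar b_i$ to $\bar e$.

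Stretch $M$ over $Z$. By 1.7(1) we can identify $P^*$ with $P$ over $Z$. Then $N=M^*$ is a model, and $\bar b_i\equiv_N\bar e$ for all $\bar e\in E_i$. So $\bar b_i$ realizes $r_i$ over every $\theta^*$-tuple from $N$. Apply 1.7(4).

2) Apply (1) to a common realization of $r|M$ and $r'|M$, and use 2.2(4). $\square_{2.3}$

For global types $p,q$ define the global type $p\otimes q$ as follows. If both are invariant over the small set $C$, then $\bar a\bar b\models(p\otimes q)|C$ iff $\bar b\models q|C$ and $\bar a\models p|C\bar b$. The product is associative, and we write $p^n$ for powers.

**2.4 Claim.**

1) *The product is commutative. So $p^n$ is invariant under permutations of its variables.*

2) *For small tuples, $\bar b\downarrow_N\bar c$ iff $\bar c\downarrow_N\bar b$ iff $\bar b\downarrow_NN_1$ for some model $N_1\supseteq N\cup\bar c$.*

3) *Let the model $N$ be the union of an increasing chain $\langle M_\alpha:\alpha<\delta\rangle$ of submodels, where $\delta<\mu^+$ is a limit ordinal. Let $r$ be a global type in finitely many variables based on $N$. Then $r$ is based on some $M_\alpha$. Moreover, if $\bar b\models r|M_\alpha$ for all $\alpha$, then $\bar b\models r|N$.*

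*Proof.* 1) Choose long sequences $\bar a_\alpha,\bar b_\alpha$ realizing $p,q$ over $C$ and all earlier tuples. Apply 1.7(3) to the tuples $\bar a_\alpha\bar b_\alpha C$.

2) The first equivalence is (1). For the second, realize the global type of $\bar b$ over any model containing $N\cup\bar c$, and conjugate the realization to $\bar b$ over $N\cup\bar c$, using 1.10.

3) We may assume that $\delta$ is regular, so $\delta<\mu$. If $r$ is based on no $M_\alpha$, then by 2.2 there are $C_\alpha\subseteq N$ of size $\le\sigma$ such that $r|C_\alpha$ is not realized in $M_\alpha$. But $r|\bigcup_\alpha C_\alpha$ is realized by a finite tuple from $N$, a contradiction. For the last assertion, $r$ and the global type of $\bar b$ over $N$ are both based on some $M_\alpha$ of size $\ge\rho$. They are equal by 2.3(2). $\square_{2.4}$

**2.5 Definition.** Let $N$ be a model and $b$ an element. A small tuple $\bar d$ beginning with $b$ is *dominated over $N$* if $b\downarrow_NN_1$ implies $\bar d\downarrow_NN_1$ for all models $N_1\ge N$. A *hull of $b$ over $N$* is a model which contains $N$ and is the union of an increasing $\omega$-sequence of small submodels, each enumerated by such a tuple.

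**2.6 Claim.**

1) *If $\bar d$ is dominated over $N$, $\bar d'$ is a small tuple extending it and $A\subseteq N$ is small, then some conjugate of $\bar d'$ over $A\bar d$ is dominated over $N$.*

2) *If $\bar d$ is dominated over $N$, then for some small $M\le N$, $\bar d'\equiv_{Mb}\bar d$ implies $\bar d'\equiv_N\bar d$.*

3) *Hulls exist. A hull of $b$ over $N$ embeds over $N\cup\{b\}$ into any model containing $N\cup\{b\}$.*

*Proof.* Let $\theta$ bound the lengths.

1) Try to choose a continuous chain of models $N_\alpha$, for $\alpha\le\sigma(\theta)^+$, such that $N_0=N$, $b\downarrow_NN_\alpha$, and $\bar d'\downarrow_{N_\alpha}N_{\alpha+1}$ fails. Limit stages are allowed by 2.4(3). We cannot finish, since the global type of $\bar d'$ over the last model would be based on an earlier one. So $\bar d'$ is dominated over some $N_\alpha$.

Let $r$ be the global type of $\bar d$ over $N$, so $\bar d\models r|N_\alpha$. Take an automorphism $g$ over $A$ which fixes $r$ and maps $N_\alpha$ onto $N$. Then $g\bar d\equiv_N\bar d$, so we may assume that $g\bar d=\bar d$. Now $g\bar d'$ is as required.

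2) Let $r$ be as above. Take $M\le N$ of size $h(\sigma(\theta))$ on which $r$ is based. Let $\bar d'\equiv_{Mb}\bar d$, and let $r'$ be the global type of $\bar d'$ over $N$. The types $r,r'$ have the same restriction to the first variable. By 2.3(2) they agree on a model $N_0$ on which $r$ is based.

By 2.2(5), realizations of $r|N_0$ are dominated over $N_0$. So for every model $N_1\ge N_0$, a realization of $r'|N_1$ realizes $r|N_1$. Hence $r'=r$.

3) Write $N=\bigcup_nC_n$ with $C_n$ small. Start from $\bar d_0=\langle b\rangle$. By (1), extend $\bar d_n$ to a dominated tuple $\bar d_{n+1}$ enumerating a submodel which contains $C_n$. The union is a hull.

Given any hull $\bigcup_n\bar d_n$ and a model $P\supseteq N\cup\{b\}$, use (2) and 1.7(1) to choose increasing tuples $\bar d'_n$ in $P$, beginning with $b$, with $\bar d'_n\equiv_N\bar d_n$. The union of the maps $\bar d_n\mapsto\bar d'_n$ is the required embedding. $\square_{2.6}$

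**2.7 Definition.** A global 1-type is *algebraic* if it is the type of an element of $\mathfrak C$. A non-algebraic $p$ is *minimal* if, whenever $p$ is based on a submodel $M$ of size $\rho$, it is the only non-algebraic global type extending $p|M$.

If $p$ is minimal and based on the model $N$, a set $B$ is *free over $N$* if each $n$-tuple of distinct members of $B$ realizes $p^n|N$.

An algebraic type based on a model is the type of an element of that model, by 1.7(1).

**2.8 Claim.**

1) *There is a minimal type.*

2) *If $p$ is minimal and based on $N$, and $N<N'$ are models, then $p|N$ is realized in $N'$.*

3) *If $p$ is minimal and $q$ is a non-algebraic global 1-type, then some global type $r(y,x)\ne q\otimes p$ extends $q(y)$ and $p(x)$.*

*Proof.* 1) Start with $a\notin N_0$. As long as possible, choose $N_{n+1}\ge N_n$ such that $a\notin N_{n+1}$ and $a\downarrow_{N_n}N_{n+1}$ fails. By 2.4(3) this stops at some $N_n$. Let $p$ be the global type of $a$ over $N_n$. It is the only non-algebraic global extension of $p|N_n$, since another one would give a next step after conjugating over $N_n$. Now use 2.2(5) and 2.3(2).

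2) Suppose not. By 2.2(5) we can build a strictly increasing continuous chain $\langle N_\alpha:\alpha<\mu^+\rangle$, with $N_0=N$, such that $N_{\alpha+1}$ omits $p|N_\alpha$. Its union is saturated, by categoricity in $\mu^+$. So some $x\in N_{\alpha+1}\setminus N_\alpha$ realizes $p|N$. By minimality $x\models p|N_\alpha$, a contradiction.

3) Let $p,q$ be based on $N$, and let $y\models q|N$. By (2), a hull of $y$ over $N$ contains some $x\models p|N$. Let $r$ be the global type of $(y,x)$ over $N$. If $r=q\otimes p$, then by 2.4(2) we have $y\downarrow_NN_1$ for a model $N_1\supseteq N\cup\{x\}$. By domination $x\models p|N_1$, which is impossible. $\square_{2.8}$

**2.9 Lemma.** *Let $p$ be minimal and based on $N$, and let $N\le P,P'$ be models. Let $B\subseteq P$ and $B'\subseteq P'$ be free over $N$, and let $f:B\to B'$ be a bijection. Then $\mathrm{id}_N\cup f$ extends to an automorphism of $\mathfrak C$. If $B,B'$ are maximal free subsets of $P,P'$, it can be chosen to map $P$ onto $P'$.*

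*Proof.* List $B$ as $\langle b_\alpha:\alpha<\delta\rangle$, with $\delta\le\mu$. We build continuous chains $N_\alpha\le P$ and $N'_\alpha\le P'$ starting from $N$, and increasing isomorphisms $g_\alpha:N_\alpha\to N'_\alpha$ over $N$. We require that $N_{\alpha+1}$ is a hull of $b_\alpha$ over $N_\alpha$ and that $g_{\alpha+1}(b_\alpha)=f(b_\alpha)$.

At each stage $\{b_\beta:\beta\ge\alpha\}$ is free over $N_\alpha$, and likewise on the primed side.

[Why? At limits use 2.4(3). At a successor, let $N_{\alpha+1}=\bigcup_n\bar d_n$, and let $\bar x$ be a $k$-tuple of distinct later elements. Then $b_\alpha\downarrow_{N_\alpha}\bar x$. By domination and 2.4(2), $\bar x\downarrow_{N_\alpha}\bar d_n$ for all $n$. So $\bar x\models p^k|N_{\alpha+1}$ by 2.4(3).]

Hence $g_\alpha$ extends to an automorphism sending $b_\alpha$ to $f(b_\alpha)$. By 2.6(3), choose $N_{\alpha+1}$ inside $P$, and embed its image into $P'$ over $N'_\alpha\cup\{f(b_\alpha)\}$. This carries out the construction and proves the first assertion.

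If $N_\delta\ne P$, then by 2.8(2) some $x\in P$ realizes $p|N_\delta$, and $B\cup\{x\}$ is free over $N$. So for maximal $B,B'$ we get $N_\delta=P$ and $N'_\delta=P'$. $\square_{2.9}$

## §3 Going down

We show that a submodel $M$ of size $\kappa$ realizes all types of tuples of length less than $\kappa$. Morley's method gives this only for finite tuples, since an infinite tuple may need terms of unbounded arity. So we move an infinite tuple toward $M$ in $\omega$ rounds. Each round changes the type over $M$ of every entry still outside $M$, and no entry can change forever.

**3.1 Hypothesis.** $\kappa<\mu$ is suitable, and *tiny* means of size $<\kappa$. Note that $\rho<\kappa$. Also, $M\le\mathfrak C$ has size $\kappa$.

**3.2 Claim.** *Let $A\subseteq M$ be tiny and let $r$ be a global type in finitely many variables. Then $r|A$ is realized in $M$, and some conjugate of $r$ over $A$ has a base in $M$.*

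*Proof.* Take a model $N\cong\mathrm{EM}(\mu)$ containing $M$. Stretch $M$ over $A$, using 1.2 with $\theta=|A|+\sigma$, and identify $N^*$ with $N$ over $A$. After conjugating over $A$, we may assume that $r$ is based on the model $M^*$. By 2.2(1),(4), it has a base $E$ in $M^*$ consisting of realizations of $r|A$. By 2.2(2), we may assume that for one $n$, all entries of $E$ are Skolem terms in at most $n$ indiscernibles.

The indiscernibles used form a well ordered set of size $\le\sigma$. By 1.2, replace them, preserving order, by members of a sequence in $M$ with the same $2n$-types. The terms then give a set $E'$ of tuples from $M$ such that $AE'$ and $AE$ have the same pattern. An automorphism over $A$ taking $E$ to $E'$ gives both assertions. $\square_{3.2}$

**3.3 Claim.** *For each finite $\bar y$ there is a unique global type $\mathrm{Av}(\bar y/M)$ which is based on $M$ and is realized by $\bar y$ over every tiny subset of $M$. It has a base in $M$.*

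*Proof.* Let $N$ be a model containing $M\cup\bar y$. Let $\rho\le\theta<\kappa$, and let $H$ be $\theta$-closed. By 3.2 there is $\bar y'\in M$ with $\bar y'\equiv_{H\cap M}\bar y$. By 1.8 there is a type $q\in H$ over $N$ realized by $\bar y'$ over $H\cap N$.

For every $C\subseteq N$ of size $\le\theta$, the type $q|C$ is realized in $M$, and it is realized by $\bar y$ if $C\subseteq M$. This is clear for $C\in H$, and follows for all $C$ by elementarity. So $q$ has a base in $M$, by 2.2(1). By 2.3(2), its global extension does not depend on $\theta$ and is unique. $\square_{3.3}$

If $y\notin M$, then $\mathrm{Av}(y/M)$ is not algebraic. Indeed, by 3.2, an algebraic type based on $M$ is the type of an element of $M$.

By 2.8(1) and 3.2, fix a minimal type $p$ based on some $M_*\le M$ of size $\rho$. Let $X$ be the set of realizations of $p|M_*$. By minimality,

$$(*)\qquad x\in X\setminus M\ \text{ implies }\ \mathrm{Av}(x/M)=p.$$

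**3.4 Claim.** *If $A\subseteq M$ and $B\subseteq X$ are tiny, then some automorphism over $A$ maps $B$ into $M$.*

*Proof.* Choose $B_0\subseteq B$ maximal such that $\mathrm{Av}(\bar x/M)=p^n$ for every $n$ and every $n$-tuple $\bar x$ of distinct members of $B_0$. For each $x\in B\setminus B_0$ there is such a tuple $\bar x$ with $\mathrm{Av}(x\bar x/M)\ne p^{n+1}$. By 2.3(2), these two types differ on some $C_x\le M$ of size $\rho$ including $M_*$. So $x$ does not realize $p|C_x\bar x$. Enlarge $A$ to include $M_*$ and all the $C_x$.

Take $M_1\le M$ of size $h(|A|+|B|)$ including $A$. By 3.2, choose $B_1\subseteq M$ of size $|B_0|$ whose members successively realize $p$ over $M_1$ and their predecessors. By 2.3(1), both $B_0$ and $B_1$ are free over some model $N\supseteq A$. By 2.9, an automorphism $g$ over $N$ maps $B_0$ onto $B_1$.

For $x\in B\setminus B_0$, the element $gx\in X$ does not realize $p$ over the tiny subset $C_x\cup g\bar x$ of $M$. So $gx\in M$ by $(*)$. $\square_{3.4}$

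**3.5 Claim.** *Let $y\notin M$ and $q=\mathrm{Av}(y/M)$. There are $x\in X$ and $C\subseteq M$ of size $\rho$ such that $y$ does not realize $q|Cx$.*

*Proof.* Take $r$ as in 2.8(3). By 3.2, after applying an automorphism which fixes $p$ and $q$, we may assume that $r$ is based on $M$. Let $C\le M$ have size $\rho$, include $M_*$, and be such that $q$ and $r$ are based on it. By 2.3(2), $r|C\ne(q\otimes p)|C$. Choose $x$ with $yx\models r|C$. $\square_{3.5}$

**3.6 Main Claim.** *If $A\subseteq M$ and $\bar b$ are tiny, then some tuple in $M$ has the type of $\bar b$ over $A$.*

*Proof.* We choose increasing tiny $M_n\le M$ with union $M$, automorphisms $f_n$ over $M_n$, and automorphisms $g_n$, where $g_0=\mathrm{id}$ and $g_{n+1}=f_ng_n$. For an entry $y$ of $\bar b$, write $y_n=g_ny$ and $q_n^y=\mathrm{Av}(y_n/M)$. Given $g_n$, we arrange that:

(a) $A\cup M_*\subseteq M_n$, and every $q_n^y$ is based on $M_n$;

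(b) if $y_n\in M$, then $y_n\in M_n$;

(c) if $y_n\notin M$, and $x,C$ are chosen for $y_n$ by 3.5, then $C\subseteq M_n$ and $f_nx\in M$.

The choice of $f_n$ is possible by 3.4. By (a), $f_n$ fixes $q_n^y$. So in case (c), $y_{n+1}$ does not realize $q_n^y$ over $C\cup\{f_nx\}\subseteq M$. Hence

$$(**)\qquad y_n\notin M\ \text{ implies }\ q_{n+1}^y\ne q_n^y.$$

The maps $g_n^{-1}\restriction M_n$ increase with $n$. Their union $e$ is an isomorphism over $A$ from $M$ onto some $M'\le\mathfrak C$.

Let $y$ be an entry of $\bar b$, and let $q=\mathrm{Av}(y/M')$. By 3.3 and 2.2(2), $q$ is based on $e(M_n)$ for all large $n$. For these $n$, the types $g_nq$ and $q_n^y$ are both based on $M_n$, and both are realized over $M_n$ by $y_n$. So they are equal, by 2.3(2). Therefore, for large $n$,

$$q^y_{n+1}=f_ng_nq=f_nq^y_n=q^y_n.$$

By $(**)$ and (b), $y_n\in M_n$. So $y=e(y_n)\in M'$.

Thus $\bar b$ lies in $M'$. By 1.5, $e^{-1}$ preserves the type of $A\bar b$. So $e^{-1}(\bar b)$ is as required. $\square_{3.6}$

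**3.7 Conclusion.** *$\mathfrak K$ is categorical in $\kappa$.*

*Proof.* Write a given member of $K_\kappa$ as an increasing union of tiny submodels $M_n$, for $n<\omega$. By 1.6, the type of each $M_n$ is realized by the image of an embedding into $\mathfrak C$. By 1.7(1), these embeddings can be chosen increasing. So every member of $K_\kappa$ embeds into $\mathfrak C$. Any two submodels of $\mathfrak C$ of size $\kappa$ are isomorphic, by 3.6 and back and forth in $\omega$ steps. $\square_{3.7}$

## §4 Going up: the class of spans

In 4.1–4.4 we drop 1.3 and assume only that $\kappa$ is suitable.

**4.1 Definition.** A *geometry* for $\mathfrak K$ (at $\kappa$) consists of a cardinal $\chi\in[\lambda,\kappa)$ and the following data in each $M\in K_{\ge\chi}$. Certain tuples, of a fixed length $\le\chi$, are *anchors*. For each anchor, certain finite tuples are *generic*. We require:

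(a) embeddings preserve and reflect both notions;

(b) generic tuples have distinct entries, include the empty tuple, and are closed under permutations and subtuples;

(c) every member of $K_\kappa$ contains an anchor;

(d) if $M<M'$ are in $K_\kappa$ and the anchor is in $M$, then some $x\in M'\setminus M$ is generic; and for every such $x$ and every generic $\bar z$ from $M$, the tuple $\bar zx$ is generic.

Clause (d) then holds whenever $M<M'$ and $\|M\|\ge\kappa$. To see this, pass to $M_1'\le M'$ containing the relevant elements, such that $M_1'$ and $M_1'\cap M\le M$ have size $\kappa$.

Let $M\le M'$, with the anchor in $M$. A set $B\subseteq M'$ is *independent over $M$* if $\bar z\bar x$ is generic for every generic $\bar z$ from $M$ and every finite tuple $\bar x$ of distinct members of $B$. A *basis* of $M'$ over $M$ is a maximal independent set.

**4.2 Definition.** The *span class* $\mathfrak K'$ of a geometry consists of the three-sorted structures

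$$(P_0,P_1,P_2,\bar m,e_1,e_2,f_1,f_2)$$

such that $P_0,P_1,P_2\in K_{\ge\chi}$, the constants $\bar m$ form an anchor of $P_0$, and for $\ell=1,2$:

(a) $e_\ell:P_0\to P_\ell$ is an embedding;

(b) $f_\ell$ is a bijection from $P_0$ onto a basis of $P_\ell$ over $e_\ell(P_0)$.

The order is the substructure relation together with $\le_{\mathfrak K}$ on each sort.

**4.3 Claim.** *$\mathfrak K'$ is an a.e.c. with $\mathrm{LS}(\mathfrak K')\le\chi$. In each of its members, $\|P_\ell\|\le\|P_0\|+\kappa$.*

*Proof.* Independence is a condition on finite tuples. Maximality says that for each element outside the basis, finitely many elements of $P_0$ witness, through $e_\ell$ and $f_\ell$, that it cannot be added. By 4.1(a), both conditions pass to unions of chains. For the Löwenheim–Skolem axiom, close a set under $e_\ell$, $f_\ell$, $f_\ell^{-1}$, these witnesses, and passage to submodels of size $\ge\chi$ in each sort. The other axioms hold sort by sort.

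If $\|P_\ell\|>\|P_0\|+\kappa$, take $Q<P_\ell$ of size $\ge\kappa$ containing the ranges of $e_\ell$ and $f_\ell$. Then 4.1(d) gives an element which can be added to the basis, a contradiction. $\square_{4.3}$

**4.4 Main Lemma** (the inductive step). *Let $\mathfrak K'$ be the span class of a geometry for $\mathfrak K$.*

1) *Assume $\mathfrak K'$ is categorical in $\theta\ge\kappa$. Let $M\le M_1,M_2$ be in $K_\theta$, with the anchor in $M$. If each $M_\ell$ includes an independent set over $M$ of size $\theta$, then $M_1\cong M_2$ over $M$.*

2) *If $\theta>\kappa$ and $\mathfrak K'$ is categorical in every cardinal in $[\kappa,\theta)$, then $\mathfrak K$ is categorical in $\theta$.*

*Proof.* 1) Extend the independent sets to bases and enumerate these by $M$. This makes $(M,M_1,M_2)$ into a member of $K'_\theta$. A second member is the *double* of $(M,M_1)$, which has two copies of $M_1$ with the same basis and the same enumeration. The two sides of the double are isomorphic over its sort $P_0$. The two members are isomorphic, so the same is true of $M_1$ and $M_2$ over $M$.

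2) There is a member of size $\theta$, by 1.1(3). Let $M,M'\in K_\theta$, and fix anchors in them by 4.1(c). Choose a continuous chain $\langle M_i:i<\theta\rangle$ with union $M$ such that:

- $M_0$ contains the anchor;
- $\|M_i\|=\kappa+|i|$;
- $M_{i+1}$ includes an independent set over $M_i$ of size $\|M_i\|$.

For the last demand, apply 4.1(d) along a chain of $\|M_i\|$ submodels of $M$, each of size $\|M_i\|<\theta$. Choose $\langle M'_i:i<\theta\rangle$ for $M'$ in the same way.

The doubles of $(M_0,M_1)$ and $(M_0',M_1')$ are isomorphic. So there is an isomorphism $M_0\to M_0'$ matching the anchors. By (1), any such isomorphism $M_i\to M_i'$ extends to one from $M_{i+1}$ onto $M'_{i+1}$. Taking unions at limits, we get $M\cong M'$. $\square_{4.4}$

**4.5 Lemma.** *Assume 1.3, and let $\kappa<\mu$ be suitable. Then $\mathfrak K$ has a geometry at $\kappa$, with $\chi=h(h(\rho))$, whose span class is categorical in $\mu$.*

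*Proof.* Let $p$ be minimal and based on a submodel $M_*$ of size $\rho$, enumerated by $\bar m$. Using 1.6, let the anchors be the tuples of type $\mathrm{tp}(\bar m)$. Call an $n$-tuple $\bar x$ generic for the anchor $\bar m'$ if $\mathrm{tp}(\bar x\bar m')=p^n(\bar m)$.

*Stage A: this is a geometry.* Clauses (a) and (b) hold by 1.6 and 2.4(1). Clause (c) holds by 3.6 and 3.7. For (d), we may assume that $M_*\le M<M'\le N$, where $N$ is a model and $\bar m$ is the anchor. The second half of (d) is then $(*)$ of §3.

Suppose that no element of $M'\setminus M$ is generic. Stretch $M$ over $M_*$, and identify $N^*$ with $N$ over $M_*$. We get models $M^*<M'^*$ including $M_*$. Each element of $M'^*\setminus M^*$ has, together with $\bar m$, the pattern of an element of $M'\setminus M$. So it is not generic. This contradicts 2.8(2).

*Stage B: over a model $N\supseteq M_*$, a set is independent iff it is free.* Free sets are clearly independent. Conversely, let $\bar x$ list $n$ distinct members of an independent set, and let $\bar c$ be a $\lambda^*$-tuple from $N$. By 1.7(4), it suffices to show that $\bar x\models p^n|\bar c$.

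Choose $\bar x_\alpha\in N$, for $\alpha<\sigma$, having the type of $\bar x$ over $M_*$, $\bar c$ and the earlier tuples. By induction, every finite concatenation of distinct $\bar x_\alpha$'s is generic. By 2.3(1) applied to $M_*$, their entries form a free set over some model $N_0$ on which $p$ is based.

Take a chain of models $\langle N_\beta:\beta<\mu^+\rangle$ starting from $N_0$, with union $\mathfrak C$, and tuples $\bar y_\beta\in N_{\beta+1}$ realizing $p^n|N_\beta$. By 2.2(1), some $\sigma$ of the $\bar y_\beta$ form a base of $p^n$. Their entries are free over $N_0$. So by 2.9, this base is conjugate over $N_0$ to $\{\bar x_\alpha:\alpha<\sigma\}$, which is therefore also a base of $p^n$. Hence some $\bar x_\alpha$ realizes $p^n|\bar c$, and so does $\bar x$.

*Stage C: categoricity.* Take a model $N\supseteq M_*$, and a model $P\ge N$ containing a free set of size $\mu$. Their double shows that $K'_\mu\ne\emptyset$.

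Now take two members of $K'_\mu$. All their sorts have size $\mu$, by 4.3. By 1.7(1), we may identify both sorts $P_0$ with $N$, matching the anchors with $\bar m$. Embed the four remaining sorts into $\mathfrak C$ over $N$. By Stage B, the bases are maximal free sets. For $\ell=1,2$, Lemma 2.9 gives an isomorphism $P_\ell\to P'_\ell$ over $N$ which extends $f'_\ell\circ f_\ell^{-1}$. Together with $\mathrm{id}_N$, these form an isomorphism of the two members. $\square_{4.5}$

## §5 Final conclusions

Fix $\kappa=\beth_\kappa$ of cofinality $\aleph_0$. An a.e.c. with Löwenheim–Skolem number $\le\chi<\kappa$ is determined by its restriction to size $\le\chi$, and every $(\le\chi)$-a.e.c. lifts to one; see [Sh 600, 1.23, 1.24]. A geometry is likewise determined by its restriction to size $\chi$. So such classes and geometries have codes in $V_\kappa$, and we quantify over them through their codes.

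**5.1 Definition.** A family $\mathcal F$ of a.e.c.'s with Löwenheim–Skolem numbers $<\kappa$ is *closed* if each of its members is categorical in $\kappa$ and has a geometry whose span class belongs to $\mathcal F$.

**5.2 Theorem.** *For an a.e.c. $\mathfrak K$ with $\mathrm{LS}(\mathfrak K)<\kappa$, the following are equivalent:*

(a) *$\mathfrak K$ is categorical in arbitrarily large cardinals;*

(b) *$\mathfrak K$ belongs to a closed family;*

(c) *$\mathfrak K$ is categorical, and has amalgamation, in every $\theta\ge\kappa$.*

*Proof.* (a)$\Rightarrow$(b). We show that the family of all classes satisfying (a), with Löwenheim–Skolem number $<\kappa$, is closed. Let $\mathfrak K$ be such a class. By 0.2, Hypothesis 1.3 holds for all large enough suitable $\mu$. So $\mathfrak K$ is categorical in $\kappa$, by 3.7.

For each such $\mu$, Lemma 4.5 gives a geometry whose span class is categorical in $\mu$. There is only a set of geometries, so one of them serves for arbitrarily large $\mu$. By 4.3, its span class belongs to the family.

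(b)$\Rightarrow$(c). Each member of a closed family has a model of size $\kappa$, which exceeds its Hanf number. So it has arbitrarily large models. We prove by induction on $\theta\ge\kappa$ that all members are categorical in $\theta$. For $\theta=\kappa$ this is given, and for $\theta>\kappa$ it is 4.4(2).

For amalgamation, let $M\le M_1,M_2$ be in $K_\theta$, and fix an anchor in $M$. No member of $K_\theta$ is maximal, since $\mathfrak K$ is categorical in $\theta$ and has a larger model. So by 4.1(d) we can extend each $M_\ell$, within $K_\theta$, to include an independent set over $M$ of size $\theta$. By 4.4(1), the two extensions are isomorphic over $M$.

(c)$\Rightarrow$(a) is trivial. $\square_{5.2}$

*Proof of 0.1.* The first beth fixed point above $\mathrm{LS}(\mathfrak K)$ has cofinality $\aleph_0$. So part (1) is the implication (a)$\Rightarrow$(c) of 5.2.

For part (2), a family as in 5.1 is coded by a subset of $V_\kappa$. Whether it is closed depends only on structures of size $\le\kappa$ and maps between them, and these are coded in $V_{\kappa+1}$. So 5.2(b) holds in $W$ iff it holds in $V$. Now apply 5.2 in both. $\square_{0.1}$
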